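\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{IntroThm}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Not}[equation]{Notation}

\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fg}{{\mathfrak g}}
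\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\Qp}{\breve{\Q}_p}
\newcommand{\Zp}{\breve{\Z}_p}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\lr}[1]{\langle{#1}\rangle}
\newcommand{\wt}[1]{\Vert{#1}\Vert}

\begin{document}

\title[Semistable abelian varieties with fixed bad primes]
{Infinitely Many Simple Semistable Abelian Varieties with a Fixed Set of Bad Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that there is a squarefree integer $N$ for which infinitely many isogeny classes of absolutely simple semistable abelian varieties over $\Q$ have good reduction outside $N$. Their dimensions are unbounded. Thus the finite classifications of Fontaine, Abrashkin and Schoof have no counterpart for general $N$.

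The varieties come from a stable curve over $\Z$ whose \'etale fundamental group has an infinite pro-$2$ quotient. To find that curve, we build an infinite \'etale tower over the function field of a modular curve $X_0(2n)$, totally degenerate at a cusp. We then restrict it to an ample curve on the resulting surface, chosen to be semistable at every prime.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fontaine \cite{Fon} and Abrashkin \cite{Ab} proved that no non-zero abelian variety over $\Q$ has good reduction everywhere. Their method has since been used to determine, for a few squarefree integers $N$, all abelian varieties $A_{/\Q}$ such that
\begin{equation}\label{AIntro}
\fbox{$A$ is simple, semistable and has good reduction outside $N$.}
\end{equation}
There are none for $N=2,3,5,6,7,10,13$ \cite{BK1,Cal,Sch}. For $N=11,15,19,23$, the only one up to isogeny is $J_0(N)$, by work of Schoof and of Campagna and Goodman; see \cite{Sch,CG}.

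For an arbitrary prime $N=p$, Brumer and Kramer \cite{BK2} consider the case in which $A$ is \emph{prosaic}, meaning that it also has good reduction at $2$ and that $\Q(A[2])/\Q$ is a $2$-extension. When $\End A=\Z$, they show that $2\dim A+2$ is at most the $2$-part of the class number of $\Q(\sqrt{-p})$.

Faltings' finiteness theorem \cite{Fal} requires the dimension to be fixed. Each of the results above goes further, by bounding the dimension in terms of the bad primes alone. Without semistability no such bound is possible, as the Fermat curves of degree $2^m$ show. Semistability excludes these examples, as well as twists by Artin representations and all but finitely many factors of modular Jacobians. The basic question is therefore whether \eqref{AIntro} always has finitely many solutions. We show that it does not.

\begin{IntroThm}\label{MainAV}
There is a squarefree integer $N$ and a sequence of abelian varieties $A_1,A_2,\dots$ satisfying \eqref{AIntro}, with $\dim A_i\to\infty$. Moreover:
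\begin{enumerate}[{\rm i)}]
\item Each $A_i$ is absolutely simple and is not of ${\rm GL}_2$-type.
\item The conductor of $A_i$ divides $N^{\dim A_i}$.
\item There is one number field $k_0$ such that every $k_0(A_i[2])/k_0$ is a $2$-extension.
\end{enumerate}
\end{IntroThm}

By (ii), Mestre's conditional lower bound $10^{\dim A}$ for the conductor \cite{Mes} has the right exponential shape even for simple semistable varieties. By (iii), only finitely many simple Galois modules occur in the $A_i[2]$. Theorem \ref{MainAV} is deduced in \S\ref{AbVar} from a statement about curves.

\begin{IntroThm}\label{MainCurve}
There is a stable curve $\cD$ over $\Z$, with smooth generic fiber $D$, and a homomorphism from $\pi_1(\cD)$ to an infinite pro-$2$ group which is surjective on $\pi_1(D_{\ov\Q})$.
\end{IntroThm}

The closest earlier results are those of Chenal \cite{Ch} and of Keller and Pagano \cite{KP}. Answering a question of Bost and Charles \cite{BC}, they construct arithmetic surfaces over $\Z$ with a section and infinite fundamental group. In \cite{KP}, the logarithm of the conductor grows at most linearly with the genus along the tower. These statements do not include semistability, and base change cannot supply it: a tower does become semistable over some number field, but restriction of scalars from a field other than $\Q$ is never semistable. The difficulty in Theorem \ref{MainCurve} is to have semistable reduction over $\Q$ itself, at the wild prime $2$ and at all the tame primes simultaneously.

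In \S\ref{Groups}, we give a criterion of Golod--Shafarevich type for the coinvariants of an open subgroup of a pro-$2$ group to be infinite. It rests on ideas of Ershov and Jaikin-Zapirain \cite{EJ}: the weighted Schreier formula, and the principle that a subgroup of infinite weighted index can be made finite in a large quotient. We need an equivariant version, which is proved in full.

In \S\ref{Tower}, the criterion is applied to the generic elliptic curve over $X_0(2n)$, punctured along its cyclic subgroup of order $n$. The fiber has $n$ loops. To first order the monodromy has only about $n/2$ generators, because the linking of two punctures is an even function of their difference. When $\phi(n)/n$ is small, this leaves room for relations forcing total degeneration at a cusp. Quotients of fiber groups of this general kind were proposed by Bogomolov and Katzarkov \cite{BoKa} in connection with Shafarevich's convexity conjecture, for which a counterexample has recently been given in \cite{OA}. We use no result from these two papers.

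The curve $X_0(2n)$ has no rational point at which to specialize to a smooth fiber. In \S\ref{Descent}, we use instead an ample curve in the total space which, at each troublesome prime $p$, lies $p$-adically close to the union of a section and several nearly degenerate fibers.

Subgroups and ideals of profinite objects are understood to be closed, and generation is topological. We write $\Zp$ for the completed maximal unramified extension of $\Z_p$ and $\Qp$ for its field of fractions.

\section{Input from pro-$2$ groups}\label{Groups}

Throughout this section, fix a real number $0<t<1$. Let $V=V^0\supseteq V^1\supseteq\cdots$ be a finite dimensional filtered $\F_2$-vector space, with $V^j=0$ for large $j$. Its \emph{weight} is
\[
\wt{V}=\sum_j t^j\dim\gr^jV=(1-t)\sum_j t^j\dim V/V^{j+1}.
\]
Subspaces and quotients carry the induced filtrations, so weight is additive in exact sequences. The second expression gives two inequalities:
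\begin{align}
\wt{V'}&\le t^e\wt{V} &&\text{if a surjection $V\to V'$ raises the filtration by $e$},\label{Shift}\\
\wt{V_\Gamma}&\ge \wt{V}/|\Gamma| &&\text{for coinvariants under a finite $2$-group $\Gamma$}.\label{Coinv}
\end{align}
If a finite group $\Lambda$ of odd order acts on $V$ and $\lambda\in\Lambda$, define $\wt{V}_\lambda$ by replacing $\dim\gr^jV$ with the value at $\lambda$ of the Brauer character of $\gr^jV$. This is multiplicative for tensor products, and $|\Lambda|\,\wt{V^\Lambda}=\sum_\lambda\wt{V}_\lambda$.

\begin{Not}
Let $\Delta$ be a free pro-$2$ group of rank $d$ and let $I$ be the augmentation ideal of $\cR=\F_2[[\Delta]]$. Set $\Delta_j=\Delta\cap(1+I^j)$ and place $H=\Delta/\Delta_2$ in degree one. For $y\in\Delta$, let $\deg y$ be the largest $j$ with $y\in\Delta_j$. For a finite set $Y\subset\Delta$, put $w(Y)=\sum_{y\in Y}t^{\deg y}$.

Any subgroup $U$ defines a restricted Lie subalgebra $\gr U$ of $\gr\Delta=\bigoplus\Delta_j/\Delta_{j+1}$. If $U$ is open, let $J=\cR(U-1)$ and set
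\[
P_U=\cR/J=\F_2[\Delta/U],\qquad V_U=J/IJ\simeq H_1(U,\F_2),
\]
with the filtrations induced by the powers of $I$.
\end{Not}

Recall that $\gr\Delta$ is generated by $H$ and that $\gr\cR$ is its restricted enveloping algebra \cite[Ch.~12]{DDMS}.

\begin{lem}\label{Schreier}
Let $\Lambda\subset\Aut\Delta$ have odd order and preserve the open subgroup $U$.
\begin{enumerate}[{\rm i)}]
\item $\wt{P_U}_\lambda=\prod_{j,\xi}(1+t^j\xi)$, where $\xi$ runs over the lifted eigenvalues of $\lambda$ on the degree $j$ part of $\gr\Delta/\gr U$.
\item $\wt{V_U}_\lambda=1+(\wt{H}_\lambda-1)\wt{P_U}_\lambda$.
\item If $U$ contains all conjugates of $y$, then the image in $V_U$ of the two-sided ideal generated by $y-1$ has weight at most $t^{\deg y}\wt{P_U}$.
\end{enumerate}
\end{lem}

\begin{proof}
The module $\gr P_U$ is a quotient of $\gr\cR/(\gr\cR\cdot\gr U)$. By the Poincar\'e--Birkhoff--Witt theorem, the latter has the graded character of the exterior algebra on $\gr\Delta/\gr U$. Both have dimension $[\Delta:U]$, so (i) holds.

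A $\Lambda$-stable complement to $I^2$ in $I$ identifies $I$ with $H\otimes\cR$ as a filtered right $\cR$-module. Hence $I/IJ\simeq H\otimes P_U$, and (ii) follows from the exact sequence $0\to J/IJ\to I/IJ\to I/J\to0$.

The image in (iii) is that of $(y-1)\cR$. Since $(y-1)J\subseteq IJ$, multiplication by $y-1$ maps $P_U$ onto it. Now apply \eqref{Shift}.
\end{proof}

\begin{Def}
A pro-$2$ group $G$ is \emph{persistent} if, for every integer $h$, it has an open normal subgroup $G_h$ such that the quotient of $G$ by the normal closure of any $h$ elements of $G_h$ is infinite.
\end{Def}

Let $M\subseteq\Aut\Delta$ be a finitely generated subgroup and let $M_1$ be an open normal subgroup with abelian quotient $Q$. Let $Y\subset\Delta$ be finite and let $\cN$ be the smallest $M$-stable normal subgroup containing $Y$. Consider the following conditions.
\begin{enumerate}
\item[H1.] $M_1$ acts trivially on $H$ and is generated by $s$ elements.
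\item[H2.] For some $Y_1\subseteq Y\cap\Delta_2$, the group $\Delta'=\lr{Y_1}\Delta_3$ is $M$-stable and the image of $M_1$ in $\Aut(\Delta/\Delta')$ has order at most $2^{s_1}$.
\item[H3.] $t\dim H/(\lambda-1)H<1$ for every $\lambda\ne1$ of odd order in $Q$.
\item[H4.] $dt>1$ and $\delta=(dt-1)(1-s_1t-st^2)-|Q|\,w(Y)$ is positive.
\end{enumerate}

\begin{theo}\label{GroupThm}
Assume {\rm H1--H4} and let $K=\Delta_j\cN$. For all large $j$, the group $G=K/\cN[K,M]$ is persistent and cannot be generated by two elements.
\end{theo}

\begin{proof}
By H1, $M_1$ is a pro-$2$ group. The odd part of $Q$ therefore lifts to a subgroup $\Lambda$ of $M$. In this proof, $U$ denotes an open $M$-stable subgroup containing $\cN$, and $\ov V_U$ is the quotient of $V_U$ by the image of $\cN$.

\smallskip
\emph{Step 1: a lower bound for coinvariants.}
Let $\fm$ be the augmentation ideal of $\F_2[[M_1]]$. Let $M_2\subseteq M_1$ be the kernel of the action on $\Delta/\Delta'$ and put $\fm_2=\fm^2+(M_2-1)$. If $\fb$ is the two-sided ideal of $\cR$ generated by $Y_1-1$, then
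\begin{equation}\label{Depth}
\fm I^i\subseteq I^{i+1},\qquad \fm_2I^i\subseteq I^{i+2}+\fb.
\end{equation}
Indeed, elements of $M_1$ and $M_2$ act as ring automorphisms congruent to the identity on generators, modulo $I^2$ and $I^3+\fb$ respectively.

Choose $\Lambda$-stable complements $\cE_1$ to $\fm_2$ in $\fm$ and $\cE_2$ to $\fm^2$ in $\fm_2$. Let $\cE=\cE_1\oplus\cE_2$, with $\cE_i$ in degree $i$. Then $\wt{\cE}\le s_1t+st^2$. Since $\cE$ generates $\fm$ as a right ideal, $\fm V_U=\cE V_U$.

Let $\Lambda'$ be $1$ or $\Lambda$, and let $e$ be the projector onto $\Lambda'$-invariants. Let $Y'$ be the union of the translates of $Y$ by representatives for $M/M_1\Lambda'$, including the identity. Write $Z$ for the image in $V_U$ of the ideal generated by $Y'-1$. By Lemma \ref{Schreier}(iii),
\[
|\Lambda'|\,\wt{eZ}\le|\Lambda'|\,\wt{Z}\le|Q|\,w(Y)\wt{P_U}.
\]
The $M_1\Lambda'$-translates of $Z$ span the image of $\cN$, so
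\[
(\ov V_U)_{M_1\Lambda'}=\operatorname{coker}\bigl((\cE\otimes V_U)^{\Lambda'}\to eV_U/eZ\bigr).
\]
This map preserves the filtrations by \eqref{Depth}, because $\fb\subseteq J$ has image in $Z$. Hence
\begin{equation}\label{Lower}
|\Lambda'|\,\wt{(\ov V_U)_{M_1\Lambda'}}\ \ge\ \sum_{\lambda\in\Lambda'}(1-\wt{\cE}_\lambda)\wt{V_U}_\lambda-|Q|\,w(Y)\wt{P_U}.
\end{equation}
By Lemma \ref{Schreier}(ii), the term $\lambda=1$ and the last term together contribute at least $\delta\wt{P_U}$.

\smallskip
\emph{Step 2: divergence.}
Let $\fg=\gr\Delta/\gr\cN$. Take $\Lambda'=1$ and $U=\Delta_j\cN$ in \eqref{Lower}. The space $\ov V_U$ is spanned by lifts of bases for the $\fg_i$ with $i\ge j$. Therefore $\sum_{i\ge j}t^i\dim\fg_i\ge\delta$ for every $j$, and $\fg$ has infinite weight.

We claim that $\fn=(\lambda-1)\fg$ also has infinite weight for each $\lambda\ne1$ in $\Lambda$. We have $\fg=\fg^\lambda\oplus\fn$ and $[\fg^\lambda,\fn]\subseteq\fn$, so $\fn+[\fn,\fn]$ is a Lie ideal. The restricted ideal that it generates is spanned by a homogeneous basis and the iterated squares of that basis. If $\wt{\fn}$ were finite, this restricted ideal would have weight at most $(\wt{\fn}+\wt{\fn}^2)/(1-t)$. The quotient of $\fg$ by it is generated by $H/(\lambda-1)H$, so has finite weight by H3. This contradiction proves the claim.

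\smallskip
\emph{Step 3: coinvariants under $M$.}
There is a constant $\kappa>0$ such that $|1+t^i\xi|\le(1+t^i)\exp(-\kappa t^i)$ for all $i$ and all $|\Lambda|$-th roots of unity $\xi\ne1$. Step 2 and Lemma \ref{Schreier}(i) now show that, as $j\to\infty$,
\[
\wt{P_U}\to\infty\quad\text{and}\quad\wt{P_U}_\lambda/\wt{P_U}\to0\quad(\lambda\ne1),
\]
uniformly for $U\subseteq K=\Delta_j\cN$. So the terms $\lambda\ne1$ in \eqref{Lower} are negligible when $\Lambda'=\Lambda$. The remaining group $M/M_1\Lambda$ is a $2$-group. By \eqref{Coinv}, for large $j$ we obtain
\begin{equation}\label{LowerM}
\wt{(\ov V_U)_M}\ \ge\ \frac{\delta}{2|Q|}\,\wt{P_U}\qquad\text{for all }U\subseteq K.
\end{equation}

\smallskip
\emph{Step 4: an upper bound.}
Let $m_1,\dots,m_{s_0}$ generate $M$ and let $Y_2\subset K$ be a finite set with $w(Y_2)\le2$. Suppose that the normal subgroup $U$ of $K$ generated by $\cN$, $[K,M]$ and $Y_2$ is open. It is $M$-stable, since it contains $[K,M]$.

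The kernel $J_K$ of $\F_2[[K]]\to\F_2[K/U]$ is generated as a left ideal by $\cN-1$ and the elements
\begin{equation}\label{Span}
m_i(a)-a,\qquad (y-1)a\qquad(a\in\F_2[[K]],\ y\in Y_2).
\end{equation}
To see this, note that $(m(a)-a)b=(m(ab)-ab)-m(a)(m(b)-b)$, so that these elements generate a two-sided ideal. It follows that the elements \eqref{Span} span $(\ov V_U)_M$. They vanish there when $a\in J_K$, so $a$ may be restricted to any set spanning $\F_2[K/U]$.

Let $g_1,g_2,\dots$ in $K$ lift a homogeneous basis for $\gr K/\gr U$, in order of increasing degree. Every coset of $U$ in $K$ is represented by some $\prod g_i^{\epsilon_i}$ with $\epsilon_i\in\{0,1\}$. Thus we may take for $a$ the products $\prod(g_i-1)^{\epsilon_i}$. By Lemma \ref{Schreier}(i),
\[
\wt{(\ov V_U)_M}\le(s_0+2)\prod_i(1+t^{\deg g_i})=(s_0+2)\,\wt{P_U}/\wt{P_K}.
\]
This contradicts \eqref{LowerM} as soon as $\wt{P_K}>2|Q|(s_0+2)/\delta$.

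For large $j$, the quotient of $G$ by the normal closure of any such $Y_2$ is therefore infinite. In particular, two elements cannot generate $G$. For $G_h$, take the image of $K\cap\Delta_i$, where $ht^i\le2$.
\end{proof}

\section{A pro-$2$ tower over $X_0(2n)$}\label{Tower}

Fix an odd squarefree multiple $n$ of $3$ with
\begin{equation}\label{nChoice}
\phi(n)/n<10^{-5}.
\end{equation}
A long enough product of consecutive odd primes will do. The curve $B=X_0(2n)$ has genus at least $2$ and is semistable at every prime, since $2n$ is squarefree \cite[VI.6]{DR}.

Let $E$ be an elliptic curve over $\Q(B)$, with a cyclic subgroup of order $2n$, representing the generic point of $B$. The Tate curve ${\mathbb G}_m/x^{2n\Z}$, with the subgroup generated by $x$, defines a rational cusp $c$ at which $\Q(B)$ has completion $\Q((x))$. After a quadratic twist over $\Q(B)$, we may assume that $E$ becomes this Tate curve over $\Q((x))$.

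Let $C\subset E$ be the subgroup of order $n$ and let $C'=C-\{0\}$. Write $\Delta$ for the maximal pro-$2$ quotient of the geometric fundamental group of $E-C'$, based at $0$. It is free of rank $d=n$, and the absolute Galois group of $\Q(B)$ acts on it.

Topologically, the family $E$ is a bundle of tori $\bT={\mathbb R}^2/\Z^2$, with linear structure group $\Gamma_0(2n)$ and $C=\lr{(1/n,0)}$. Hence the Galois group of $\ov\Q(B)$ acts on $\Delta$ through the closure $M$ of the image of $\Gamma_0(2n)$. Let $M_1$ be the closure of the image of $\Gamma_1(n)\cap\Gamma(2)$, a free group of rank
\begin{equation}\label{sBound}
s=1+\frac{n^2}{2}\prod_{p\mid n}(1-p^{-2})\le1+\frac{4n^2}{9}.
\end{equation}
The group $Q=M/M_1$ is a quotient of $(\Z/n\Z)^\times\times\Z/2\Z$.

\begin{lem}\label{Linking}
Conditions {\rm H1} and {\rm H2} hold, with $s_1=(n+1)/2$ and a set $Y_1$ of at most $(n+5)/2$ elements. If $\lambda\ne1$ has odd order in $Q$, then $\dim H/(\lambda-1)H\le1+5n/9$.
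\end{lem}

\begin{proof}
Let $\tilde\Delta$ be the pro-$2$ fundamental group of $\bT-C$, based near $0$. Then $\Delta$ is its quotient by a small loop $\gamma_0$ around $0$. Put $\tilde H=\tilde\Delta/\tilde\Delta_2$ and $L=\tilde\Delta_2/\tilde\Delta_3$. The commutator embeds $\bigwedge^2\tilde H$ in $L$, with quotient $\tilde H$. Translations by $C$ and the involution $\iota=-1$ act on these spaces.

Since $n$ is odd, $\tilde H=H'\oplus H''$. Here $H'\simeq\F_2[C]/\F_2$ is spanned by the loops around the punctures, and $H''=\tilde H^C\simeq H_1(\bT,\F_2)$. The group $\Gamma_0(2n)$ normalizes the translations, so it preserves $H'$, $H''$ and $L^C$. Its subgroup $\Gamma_1(n)\cap\Gamma(2)$ acts trivially on $H'$ and $H''$, which gives H1.

Each non-trivial character of $C$ occurs once in $\tilde H$ and the trivial character occurs twice. Thus $\dim L^C=(n-1)/2+3$. Let $Y_1$ be the image in $\Delta$ of a lifted basis for $L^C$. Then $\Delta'=\lr{Y_1}\Delta_3$ is $M$-stable.

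Let $m\in\Gamma_1(n)\cap\Gamma(2)$. Modify it by an isotopy near $0$ so that it is the identity on a disc containing the base point and $\gamma_0$. We obtain a linear map
\[
\tau\colon\tilde H\to L,\qquad\tau(g)=m(g)g^{-1},\qquad\text{with }\tau(\gamma_0)=0.
\]
The action of $m$ on $\Delta/\Delta'$ is determined by $\tau$ modulo $L^C$. As an outer automorphism, $m$ commutes with $C$ and $\iota$. So the class of $\tau$ modulo $\ad\tilde H$ is invariant under both. Averaging over $C$ gives
\[
\tau=\tau_0+\ad v,\qquad\iota\tau_0-\tau_0=\ad v'',
\]
where $\tau_0$ is $C$-equivariant, $v\in H'$ and $v''\in H''$.

Now $\tau_0(H'')\subseteq L^C$, while $\tau_0$ is determined on $H'$ by $\tau_0(\gamma_0)=[v,\gamma_0]$. Hence $v$ determines $\tau$ modulo $L^C$. Evaluating the second equation at $\gamma_0$ gives $[\iota v-v-v'',\gamma_0]=0$, so $\iota v-v\in\F_2\gamma_0$. As $\dim(H')^\iota=(n-1)/2$, there are at most $2^{(n+1)/2}$ possibilities for $v$. This proves H2.

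Finally, $\lambda$ acts on $C$ as a unit of odd order greater than $1$. It fixes at most $n/3$ points, and its other orbits have at least three points. So it has at most $5n/9$ orbits, which gives the last claim.
\end{proof}

Next we construct covers of the Tate curve with totally degenerate reduction. A nodal curve over $\Q$ will be called \emph{split} if it is obtained by gluing copies of ${\mathbb P}^1_\Q$ along pairs of rational points.

\begin{lem}\label{Theta}
There is a surjection, invariant under the Galois group of $\Q((x))$, from $\Delta$ to the pro-$2$ group
\[
\Theta=\lr{\,b,a_1,\dots,a_{n-2}\mid a_i^2\ \ (i\le n-2),\ \ [a_i,a_{i+1}]\ \ (i\le n-3)\,}.
\]
For each sufficiently small open normal subgroup $\Theta'$, the corresponding $\Theta/\Theta'$-cover of $E$ in which $0$ splits has an equivariant semistable model over $\Q[[x]]$ with split special fiber. The group does not interchange the branches at any node. The stabilizer of each component is conjugate to the image of one of $n$ fixed finite subgroups of $\Theta$.
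\end{lem}

\begin{proof}
Put $q=x^2$. As a rigid space over $\Q((x))$, $E$ is the annulus $|q^n|\le|u|\le1$ with its boundary circles identified, and $C'=\{q,\dots,q^{n-1}\}$. Consider the functions
\[
f_j=\frac{u-q^j}{u-q^{j+1}},\qquad1\le j\le n-2.
\]
Each has a square root close to $1$ on the outer circle and a square root close to $1/x$ on the inner circle. Using these roots to glue, the cover of the annulus defined by all the $\sqrt{f_j}$ gives a $(\Z/2\Z)^{n-2}$-cover $E_1\to E$ in which $0$ splits. It is algebraic by rigid GAGA. It is geometrically connected, because the inertia groups over $C'$ generate its Galois group.

Take the model of $E$ whose special fiber is an $n$-gon, with coordinate $\xi=u/q^i$ on the $i$-th side, and normalize it in $E_1$. On the $i$-th side, up to squares, $f_{i-1}$ reduces to $1-\xi$, the function $f_i$ reduces to $1-1/\xi$, and all other $f_j$ reduce to $1$. The field $\Q(\sqrt{1-\xi},\sqrt{1-1/\xi})$ is rational, since it contains $\eta=\sqrt{-\xi}$ and is the function field of the conic $\beta^2=1+\eta^2$. So every component of the special fiber is a projective line over $\Q$.

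At the node between sides $i$ and $i+1$, the completed local ring is $\Q[[x,\xi,\xi']]/(\xi\xi'-x^2)$, where $\xi'=q^{i+1}/u$. There $f_j$ is a square for $j\ne i$, and
\[
f_i=-\xi^{-1}(1-\xi)(1-\xi')^{-1}
\]
is $-\xi$ times a square. Adjoining $\eta=\sqrt{-\xi}$ and normalizing gives the rational node $\eta\eta'=x$. Hence the model of $E_1$ is semistable, with split special fiber.

The group $(\Z/2\Z)^{n-2}$ acts on the dual graph of this fiber, with quotient an $n$-gon. The two edges at vertex $0$ have trivial stabilizer. The other edge stabilizers are $\lr{a_i}$, where $a_i$ changes the sign of $\sqrt{f_i}$ alone. Each vertex stabilizer is generated by the adjacent edge stabilizers. By \cite[I.5]{Trees}, the group of all lifts of these automorphisms to the universal cover of the graph has the presentation given for $\Theta$.

A finite cover of the dual graph defines an \'etale cover of the special fiber, again split. It lifts uniquely, together with its automorphisms, to an \'etale cover of the model of $E_1$. The fiber over $0$ splits by Hensel's lemma. These covers are geometrically connected and Galois over $E$, with constant groups $\Theta/\Theta'$. All the assertions follow, the $n$ finite subgroups being the vertex groups.
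\end{proof}

\begin{Def}
Let $\Gamma$ be a finite group. A stable curve over $\Qp$ together with a $\Gamma$-torsor on it is an \emph{integral pair} if it extends to a stable curve over $\Zp$ with a $\Gamma$-torsor.
\end{Def}

It is enough to find an extension to a semistable curve with a torsor, since contracting trees of rational curves does not change the category of \'etale covers. For a smooth curve defined over $\Q_p$ and $\Gamma=1$, integrality means semistable reduction over $\Z_p$.

\begin{lem}\label{Open}
In a family of stable curves with $\Gamma$-torsors over a $\Qp$-variety $V$, the points with integral fiber form an open subset of $V(\Qp)$.
\end{lem}

\begin{proof}
Let $v$ have integral fiber, of genus $g$. Choose an affine \'etale chart $U$ of the stack $\ov{\cM}_g$ over $\Zp$ \cite{DM} and a point $u\in U(\Zp)$ giving the extension. By proper base change, we may replace $U$ by an \'etale neighborhood of $u$ over which the torsor extends to the universal curve.

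The scheme $V'=V\times_{\ov{\cM}_g}U$ is \'etale over $V$ and has a rational point $v'$ over $(v,u)$. The curve over $V'$ carries two torsors, isomorphic at $v'$. After passing to an \'etale neighborhood of $v'$, they are isomorphic everywhere. Now $U(\Zp)$ is open in $U(\Qp)$, and the map $V'(\Qp)\to V(\Qp)$ is open.
\end{proof}

\begin{theo}\label{TowerThm}
There is a smooth projective geometrically connected curve $X$ of genus at least $2$ over $\Q(B)$, a rational point $\sigma$ on $X$, a persistent pro-$2$ group $G$ and a pro-\'etale $G$-torsor on $X$, with the following properties.
\begin{enumerate}[{\rm i)}]
\item The torsor is geometrically connected and is trivial over $\sigma$.
\item Let $G'$ be an open normal subgroup of $G$ and let $p$ be any prime. For all $b\ne c$ sufficiently close to $c$ in $B(\Qp)$, the fiber $X_b$ and its $G/G'$-torsor form an integral pair.
\end{enumerate}
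\end{theo}

\begin{proof}
The presentation of $\Theta$ has $n-1$ generators and $2n-5$ relators, all in the Frattini subgroup. Choose a basis of $\Delta$ consisting of lifts of these generators and one element of $\ker(\Delta\to\Theta)$. Then the kernel is normally generated by a set $Y_0$ consisting of that element and $2n-5$ elements of $\Delta_2$.

Take $Y=Y_0\cup Y_1$ and $t=1.02/n$. Since $n>10^5$, Lemma \ref{Linking} and \eqref{sBound} give
\[
s_1t+st^2<0.973,\qquad w(Y)\le t+\tfrac52nt^2<4/n,\qquad|Q|\le2\phi(n).
\]
By \eqref{nChoice}, $\delta>0.02\cdot0.027-8\cdot10^{-5}>0$. Thus H4 holds, and H1--H3 hold by Lemma \ref{Linking}. Let $K=\Delta_j\cN$ and $G$ be as in Theorem \ref{GroupThm}. We take $j$ so large that $K/\cN$ meets trivially the images in $\Delta/\cN$ of the $n$ finite groups in Lemma \ref{Theta}.

Because $c$ is rational, the Galois group of $\Q(B)$ is generated by that of $\ov\Q(B)$ and that of $\Q((x))$. The first acts on $\Delta$ through $M$. The second acts trivially on $\Theta$, hence on its quotient $\Delta/\cN$. So the whole Galois group preserves $K$ and acts trivially on $G$. Therefore $K$ defines a cover $X\to E$ over $\Q(B)$, with a rational point $\sigma$ over $0$, and $K\to G$ defines a geometrically connected $G$-cover of $X$ which splits over $\sigma$.

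Let $X'\to X$ be the $G/G'$-cover. Over $\Q((x))$, both curves are quotients of a cover from Lemma \ref{Theta}. The quotient models are semistable with split special fibers. By the choice of $j$, the group $G/G'$ permutes freely the components and the nodes of the special fiber of $X'$. Hence $X'\to X$ is \'etale on these models and is induced on the special fiber by a cover of dual graphs. In particular the $G$-cover is pro-\'etale. As $G$ needs more than two generators, $X$ has genus at least $2$.

It follows that $X$ and its $G/G'$-torsor extend to a family of stable curves with torsors over a neighborhood of $c$ in $B$. The fiber at $c$ is split, and its torsor is trivial on each line in the normalization. Each of these lines, marked by its gluing points, extends to a stable pointed curve of genus $0$ over $\Z_p$. Gluing the extensions and their trivial torsors shows that the fiber at $c$ is an integral pair. Now (ii) follows from Lemma \ref{Open}.
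\end{proof}

\section{A stable curve over $\Z$ with an infinite tower}\label{Descent}

We keep $X$, $\sigma$ and $G$ as in Theorem \ref{TowerThm}. Choose a smooth projective surface over $\Q$, fibered over $B$, with generic fiber $X$. Regard $\sigma$ as a section and identify it with $B$. For large even $r_0$, the bundle $\cO(\sigma)|_\sigma\otimes\cO_B(r_0c)$ has a section with non-empty reduced divisor. After blowing up the corresponding points on $\sigma$, we have
\[
\cO(\sigma)|_\sigma\simeq\cO_B(-r_0c).
\]

Let $\pi$ be the projection to $B$. For large $r$, the divisor $\sigma+\pi^*(rc)$ has base locus in $\sigma$ and is ample on $\sigma$. By the Zariski--Fujita theorem \cite{Fuj}, a line bundle which is ample on its base locus is semiample. We obtain a birational morphism to a normal projective surface $W$, contracting precisely the fiber components disjoint from $\sigma$. Their image $\Sigma$ is a non-empty finite set, and $W-\Sigma$ is smooth. The induced map $\pi\colon W\to B$ has irreducible fibers, and $\sigma+\pi^*(rc)$ is ample on $W$. Let $T\subset B$ be a finite reduced subscheme containing $c$ and $\pi(\Sigma)$, outside which $\pi$ is smooth.

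\begin{Not}\label{Models}
Fix a finite set $S$ of primes, containing $2$, such that these data extend to flat projective schemes $\pi\colon\cW\to\cB$ over $\Z[1/S]$ with the following properties. The curve $\cB$ is smooth, and $\cW$ has geometrically integral fibers over $\Z[1/S]$. The closures of $T$ and $\Sigma$, denoted by the same letters, are finite \'etale. The scheme $\cW^\circ=\cW-\Sigma$ is smooth and contains the section $\sigma$. The map $\pi$ is smooth over $\cB-T$. Finally, $\sigma+\pi^*(rc)$ is ample for one, hence for all, large $r$.
\end{Not}

\begin{lem}\label{Extend}
The $G$-torsor on $X$ extends to $\cW^\circ$ and is trivial on $\sigma$.
\end{lem}

\begin{proof}
Normalize $\cW^\circ$ in the cover attached to a finite quotient of $G$. This cover is tame, since $2\in S$. In characteristic zero, a branch divisor is a fiber of $\pi$, which meets $\sigma$ transversally. By Abhyankar's lemma, its ramification index equals that of the restriction of the cover to $\sigma$ at the intersection point. That index is $1$, as the cover splits generically on $\sigma$. The only remaining candidates are the fibers over primes $p\notin S$, and the same argument applies to them. Purity of the branch locus completes the proof.
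\end{proof}

\begin{lem}\label{Weil}
For all large $m$, uniformly in $p\notin S$, the following holds. Any trivialization of $\cO(mc)$ along $T_{\F_p}$ extends to a section on $\cB_{\F_p}$ whose divisor is a single closed point of degree $m$.
\end{lem}

\begin{proof}
Line bundles of degree $m$ with a trivialization along $T_{\F_p}$ form a torsor under the degree zero ray class group of modulus $T_{\F_p}$. Its order $h$ is at most $p^{3g_B+\deg T}$, where $g_B$ is the genus of $B$. By Weil's theorem for ray class $L$-functions, $m$ times the number of closed points of degree $m$ in a given class is $p^m/h+O(p^{m/2})$. The implied constant depends only on $g_B$ and $\deg T$. For large $m$, this is positive for every $p$.
\end{proof}

We now make several choices, whose order is important. First, fix a large integer $r$ such that Lemma \ref{Weil} applies to $r$ and to $r-r_0$, and both are prime to every $p\in S$. This is possible because $r_0$ is even. Next, fix a prime $\ell\notin S$ and set
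\[
\cL=\cO_{\cW}(k\sigma)\otimes\pi^*\cO_{\cB}(krc),
\]
where $k$ is a power of $\ell$, large enough for the following to hold.
\begin{enumerate}
\item[L1.] $H^1(\cW,\cI_\Sigma\cL)=H^1(\cW,\cI_{\Sigma\cup\sigma}\cL)=0$.
\item[L2.] The sections of $\cI_\Sigma\cL$ generate $2$-jets at every geometric point of $W-\Sigma$.
\item[L3.] Every trivialization of $\cL$ along $\Sigma_{\F_\ell}$ extends to a section on $\cW_{\F_\ell}$ with smooth divisor.
\end{enumerate}
Here L1 and L2 follow from ampleness. Condition L3 follows from Poonen's Bertini theorem \cite[Thm.~1.2]{Po}: on a projective variety over a finite field which is smooth outside a finite subscheme, a positive proportion of the hypersurface sections of large degree have prescribed restriction to that subscheme and are smooth outside it.

Let $g$ be the arithmetic genus of the divisors of $\cL$. Using the persistence of $G$, fix
\begin{equation}\label{GPrime}
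G'=G_h,\qquad\text{where }h=(6g+1)|S|.
\end{equation}

Let $y$ be a local parameter at $c$, generating the conormal bundle of $c$ over $\Z[1/S]$. By Riemann--Roch, there is a function $\psi=y^{-r}+\cdots$ in $H^0(\cB,\cO(rc))$ vanishing on $T-c$. For $\nu$ a high power of $\prod_{p\in S}p$, put
\begin{equation}\label{aDef}
a=1-\nu^r\psi\in H^0(\cB,\cO(rc)).
\end{equation}
This section trivializes $\cO(rc)$ along $T$, since $\nu$ is an $S$-unit. If $p\in S$, then $\psi=\tilde y^{-r}$ for a $p$-adic analytic parameter $\tilde y$ at $c$. The zeros of $a$ are given by $\tilde y=\zeta\nu$ with $\zeta^r=1$. They are simple and, as $p\nmid r$, rational over $\Qp$. We take $\nu$ so divisible that, for every $p\in S$, Theorem \ref{TowerThm}(ii) applies to these zeros and to $G'$.

Finally, let $z$ be the section of $\cO(\sigma)$ defining $\sigma$. By L1, the sections $f$ of $\cL$ satisfying
\[
f|_\Sigma=(z\,\pi^*a)^k|_\Sigma
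\]
form an affine space $\A$ over $\Z[1/S]$. Each $f$ is a unit along $\Sigma$, so the divisors $D_f$ form a flat family of projective curves contained in $\cW^\circ$.

\begin{prop}\label{Local}
For every prime $p$, there is a non-empty open subset $\Omega_p$ of $\A(\Q_p)$, contained in $\A(\Z_p)$ if $p\notin S$, such that for $f\in\Omega_p$:
\begin{enumerate}[{\rm i)}]
\item $D_f$ is smooth and has semistable reduction.
\item If $p\in S$, then $D_f$ and its $G/G'$-torsor form an integral pair.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{Open}, it suffices to find one such $f$. For $p=\ell$, lift the section provided by L3, using L1. Assume that $p\ne\ell$, so $p\nmid k$. Let $\Gamma=G/G'$ if $p\in S$ and $\Gamma=1$ otherwise. Call a point $b\in(B-T)(\Qp)$ \emph{admissible} if $X_b$ and its $\Gamma$-torsor form an integral pair. This is an open condition.

\smallskip
\emph{Step 1: two sections on $B$.}
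There are sections $a_p$ of $\cO(rc)$ and $e_p$ of $\cO((r-r_0)c)$ over $\Q_p$, integral if $p\notin S$, such that:
\begin{itemize}
\item[$\cdot$] $a_p|_T=a|_T$ and the zeros of $a_p$ are admissible;
\item[$\cdot$] all zeros of the product $a_pe_p$ are simple and $\Qp$-rational.
\end{itemize}
For $p\in S$, take $a_p=a$ and define $e_p$ as in \eqref{aDef}, with $r-r_0$ in place of $r$ and a $p$-adically smaller $\nu$. For $p\notin S$, lift sections given by Lemma \ref{Weil}. Their divisors modulo $p$ are closed points of different degrees, and $X_b$ has good reduction at the zeros of $a_p$.

Choose a section $a'$ of $\cO(rc)$ vanishing on $T$ but at no zero of $a_p$. Choose a section $e'$ of $\cO((r-r_0)c)$ vanishing at no zero of $e_p$. For small $\eta\in\Q_p^\times$, put
\[
h_0=a_p^k-(\eta a')^k,\qquad h_\infty=e_p^k-(\eta e')^k.
\]
Since $\Qp$ contains the $k$-th roots of unity, the zeros of $h_0h_\infty$ are simple and $\Qp$-rational. The zeros $b_1,\dots,b_{kr}$ of $h_0$ are admissible, and $h_0|_T=a^k|_T$.

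\smallskip
\emph{Step 2: a cyclic cover of $B$.}
Let $B'$ be the smooth curve $v^kh_0=h_\infty$ in the projective completion of the line bundle $\cO(-r_0c)$. It is totally ramified over each $b_i$; write $b_i'$ for the point above $b_i$. We claim that, for small $\eta$, it has a semistable model over $\Zp$ in which the $b_i'$ extend to disjoint sections of the smooth locus.

The function field of $B'$ is obtained by adjoining a $k$-th root of
\[
\chi=\frac{1-(\eta e'/e_p)^k}{1-(\eta a'/a_p)^k}.
\]
Take a semistable model of $B$ over $\Zp$ in which the zeros of $a_pe_p$ are disjoint sections of the smooth locus. For small $\eta$, the sets $|a_p/a'|\le|\eta|$ and $|e_p/e'|\le|\eta|$ are unions of small closed discs, one around each of these zeros, with radii in $|\Qp^\times|$. Blow up the model so as to add one projective line for each disc. The new model is still semistable.

Outside the discs, $|\chi-1|<1$. On each new line, $\chi$ reduces to $(1-\xi^{-k})^{\pm1}$ for a suitable coordinate $\xi$. Thus the divisor of $\chi$ on the model has no vertical component and is supported on disjoint sections of the smooth locus. Since $p\nmid k$, the normalization in $B'$ is \'etale over the nodes and smooth elsewhere. This proves the claim.

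\smallskip
\emph{Step 3: smoothing.}
By L1, there is a section $\theta$ of $\cL$ over $\Q_p$ with $\theta|_\Sigma=0$ and $\theta|_\sigma=h_\infty$. Consider the family
\[
f_\epsilon=z^k\,\pi^*h_0-\epsilon^k\theta
\]
in $\A$. If $p\notin S$, then $f_\epsilon$ is integral for small $\eta$ and $\epsilon$. Take the strict transform of $f_\epsilon=0$ in the blow-up of $(W-\Sigma)\times\A^1$ along $\sigma\times\{0\}$. In the two charts $z=\epsilon v$ and $\epsilon=zv'$, its equations are
\[
v^kh_0=\theta\qquad\text{and}\qquad h_0=v'^{\,k}\theta.
\]
The fiber $D_0$ over $\epsilon=0$ is the union of $B'$ and the curves $X_{b_i}$, with $b_i'$ attached to $\sigma(b_i)$. At such a point $\theta$ is a unit, $z$ and $v'$ are local coordinates on the total space, and $\epsilon=zv'$. So the point is a node. Near $\epsilon=0$ we have a proper flat family of stable curves, smooth for $\epsilon\ne0$. It maps to $W-\Sigma$ and so carries a $\Gamma$-torsor.

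This torsor is trivial on $B'$, which maps into $\sigma$. On $X_{b_i}$, it extends to a semistable model, and after a blow-up we may assume that $\sigma(b_i)$ extends into the smooth locus. Glue these models to the model of $B'$ from Step 2. The torsors also glue, being constant along each section. Hence $D_0$ with its torsor is an integral pair. By Lemma \ref{Open}, $f_\epsilon$ has the required properties for small $\epsilon\in\Q_p^\times$.
\end{proof}

\begin{prop}\label{Global}
There is an $f\in\A(\Z[1/S])$, lying in $\Omega_p$ for all $p\in S$, such that the generic fiber of $D_f$ has semistable reduction at every prime.
\end{prop}

\begin{proof}
Let $Z\subset\A$ be the closed subset over which $D_f$ is not a nodal curve. By L2, having a singularity worse than a node at a given point of $W-\Sigma$ is a condition of codimension $4$. So $Z_\Q$ has codimension at least $2$.

Choose a non-zero polynomial $P$ over $\Z[1/S]$ vanishing on $Z$, and an integral vector $v$ at which the leading form of $P$ is non-zero. Let $S'\supseteq S$ be a finite set containing the primes dividing that value and the primes $p\le\deg P$. For any $f_0\in\A(\Z[1/S])$ and $p\notin S'$, there is a residue $m$ modulo $p$ with $P(f_0+mv)\not\equiv0\pmod p$.

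The lines in direction $v$ which meet $Z_\Q$ lie in a proper closed subvariety of $\A_\Q$. Also, $\Z[1/S]$ is dense in $\prod_{p\in S}\Q_p\times\prod_{p\in S'-S}\Z_p$. We can therefore choose $f_0$ outside that subvariety and in $\Omega_p$ for all $p\in S'$. The line through $f_0$ in direction $v$ then meets $Z$ over only finitely many primes.

By the Chinese remainder theorem, there is an integer $m$, highly divisible by the primes in $S'$, such that $f=f_0+mv$ avoids $Z$ at each of these finitely many primes outside $S'$. Then $f\in\Omega_p$ for $p\in S'$, and $D_f$ has nodal reduction at all other primes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainCurve}]
Take $f$ as in Proposition \ref{Global}. Let $D$ be the generic fiber of $D_f$. It is a smooth ample curve on $W$, hence geometrically connected, and it has genus $g\ge2$ because it dominates $B$. Let $\cD$ be its stable model over $\Z$.

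Lemma \ref{Extend} gives a homomorphism $\pi_1(D)\to G$. It is surjective on $\pi_1(D_{\ov\Q})$. Indeed, for each finite quotient of $G$, the normalization of $W_{\ov\Q}$ in the corresponding cover is an irreducible projective surface. The preimage of $D$ on it is ample and so connected.

If $p\notin S$, the $G$-torsor extends over the model $D_f$ at $p$. It therefore extends over a regular model dominating both $D_f$ and $\cD_{\Z_p}$. The exceptional fibers of the map to $\cD_{\Z_p}$ are trees of rational curves, so the torsor descends to $\cD_{\Z_p}$.

If $p\in S$, let $\Pi\to\Pi'$ be the surjection between the maximal pro-$2$ quotients of $\pi_1(D_{\Q_p})$ and $\pi_1(\cD_{\Z_p})$, with kernel $R_p$. We have $\dim H^1(\Pi,\F_2)\le2g+3$. Moreover, $H^2(\Pi',\F_2)$ injects into
\[
H^2(\cD_{\Z_p},\F_2)=H^2(\cD_{\F_p},\F_2).
\]
This group has dimension at most $2g+(2g-2)$ by the Hochschild--Serre spectral sequence, since a stable curve has at most $2g-2$ components. The five-term exact sequence gives $\dim H^1(R_p,\F_2)^\Pi\le6g+1$. Hence $R_p$ is normally generated in $\Pi$ by $6g+1$ elements. Their images in $G$ lie in $G'$, by Proposition \ref{Local}(ii).

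Let $\ov G$ be the quotient of $G$ by the normal closure of these images, for all $p\in S$. It is infinite by \eqref{GPrime}. Every finite cover of $D$ defined by $\ov G$ is \'etale over $\cD$ at every prime. So $\pi_1(D)\to\ov G$ factors through $\pi_1(\cD)$.
\end{proof}

\section{Application to abelian varieties}\label{AbVar}

Let $N$ be the product of the primes at which $\cD$ is not smooth. By Theorem \ref{MainCurve}, there are \'etale Galois covers $\cD_i\to\cD$, with $2$-groups $\Gamma_i$ of unbounded order, whose generic fibers $D_i$ are geometrically connected. Each $\cD_i$ is a stable curve over $\Z$, smooth over $\Z[1/N]$. Hence the Jacobian $J(D_i)$ and all of its factors are semistable, with good reduction outside $N$. We may assume that the genus $g_i$ of $D_i$ tends to infinity.

The next argument is a simple case of one due to Tsfasman, Vl\u adu\c t and Serre; see \cite{Ser}.

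\begin{lem}\label{Factors}
The $\Q$-simple factors of the $J(D_i)$ lie in infinitely many isogeny classes.
\end{lem}

\begin{proof}
Suppose not, and fix $p\nmid N$. Then the eigenvalues $\alpha$ of Frobenius at $p$ on all the $J(D_i)$ belong to one finite set. By simultaneous approximation of their arguments, there is an $m\ge1$ with $\operatorname{Re}\alpha^m\ge p^{m/2}/2$ for all of them. But then
\[
0\le|\cD_i(\F_{p^m})|\le p^m+1-g_i\,p^{m/2},
\]
which is impossible for large $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainAV}]
The factors in Lemma \ref{Factors} satisfy \eqref{AIntro}. By Faltings \cite{Fal}, only finitely many isogeny classes of each dimension have good reduction outside $N$. So we can select factors $A_i$ with $\dim A_i\to\infty$.

All endomorphisms of a semistable abelian variety over $\Q$ are defined over $\Q$ \cite{Rib}, so each $A_i$ is absolutely simple. A simple variety of ${\rm GL}_2$-type is modular \cite{KW}. If it satisfies \eqref{AIntro}, its newform has trivial character and level dividing $N$, so it is a factor of $J_0(N)$. Discarding finitely many $A_i$ gives (i). The conductor exponent of a semistable variety is its toroidal dimension, which gives (ii).

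For (iii), let $k_0=\Q(J(D)[2])$. Since $\Gamma_i$ is a $2$-group, the direct image of $\F_2$ under $D_i\to D$ is a successive extension of constant sheaves $\F_2$. So every composition factor of the Galois module $H^1(D_{i,\ov\Q},\F_2)$ occurs in $H^1(D_{\ov\Q},\F_2)$. The Galois group of $k_0$ therefore acts on the $2$-adic Tate module of $J(D_i)$ through a pro-$2$ group, and the same holds for each factor.
\end{proof}

\begin{Rem}
The proof does not give a usable value of $N$; condition \eqref{nChoice} alone makes it enormous. We have not determined the rings $\End A_i$. Nor have we shown that the $A_i$ can be taken prosaic, which would require $k_0=\Q$ and good reduction at $2$. It remains to decide whether some odd $N$ carries infinitely many simple prosaic varieties, and whether \eqref{AIntro} has finitely many solutions whenever $N$ is prime.
\end{Rem}

\end{document}
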